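\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}

\title[Hessian estimates and extremal eigenvalues]{Hessian Estimates, Isaacs Equations and Extremal Eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\lambda_1\le\dots\le\lambda_n$ denote the eigenvalues of the Hessian. We prove that viscosity solutions of $\lambda_1+\lambda_n=0$ are locally $C^{1,1}$, with an estimate independent of the dimension. For $n\ge3$ this equation is degenerate and neither convex nor concave. The best regularity previously available was Lipschitz continuity, and $C^{1,1}$ is optimal. The same regularity holds for $\sum a_i\lambda_i=0$ when $a_1,a_n>0$ and the total variation of the weights is at most $a_1+a_n$; for general weights it fails. These results come from a one-sided second derivative estimate for degenerate Isaacs equations with separated controls. Right-hand sides in $L^p$ are treated in the Appendix.
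\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to determine the interior regularity of viscosity solutions of
\begin{equation}\label{midrange}
\lambda_1(D^2u)+\lambda_n(D^2u)=0,
\end{equation}
where $\lambda_1(X)\le\dots\le\lambda_n(X)$ are the eigenvalues of a symmetric $n\times n$ matrix $X$. The left-hand side is the model case of the weighted partial trace operators
\begin{equation}\label{weighted}
F_a(X)=\sum_{i=1}^n a_i\lambda_i(X),\qquad a_i\ge0,\quad a_1>0,\quad a_n>0,
\end{equation}
which arise from two-player zero-sum games (\cite{FV}, \cite{BHPR}; see also \cite{BR}).

In the plane, \eqref{midrange} is Laplace's equation. For $n\ge3$, both standard routes to differentiability are closed. The operator is neither convex nor concave, so the Evans--Krylov theory does not apply. It is not uniformly elliptic, so difference quotients of solutions are not governed by the Krylov--Safonov theory. Indeed, its linearization at a generic matrix has rank two.

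Nevertheless, solutions do have some regularity. Ferrari and Vitolo \cite{FV} proved the Alexandrov--Bakelman--Pucci (ABP), Harnack and H\"older estimates for \eqref{weighted}. Blanc, Han, Parviainen and Ruosteenoja \cite{BHPR} obtained H\"older estimates through the associated game. Vitolo \cite{Vit} proved a Lipschitz estimate for solutions that extend to an unbounded domain and vanish at infinity, and interior Lipschitz estimates for operators of this kind were obtained recently in \cite{Lip}. To our knowledge it has remained open, in every dimension $n\ge3$, whether solutions of \eqref{midrange} are $C^1$. We show that their second derivatives are in fact bounded.

\begin{thm}\label{main}
Let $F_a$ be as in \eqref{weighted}, and suppose that
\begin{equation}\label{TV}
\sum_{i=1}^{n-1}|a_{i+1}-a_i|\le a_1+a_n .
\end{equation}
Let $u\in C(B_R)$ be a viscosity solution of $F_a(D^2u)=0$. Then $u\in C^{1,1}_{\rm loc}(B_R)$, and
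\begin{equation}\label{C11}
R\,\|Du\|_{L^\infty(B_{R/2})}+R^2\,\|D^2u\|_{L^\infty(B_{R/2})}\le C\osc_{B_R}u,
\end{equation}
where $C$ depends only on $a$. For equation \eqref{midrange}, $C$ is an absolute constant.
\end{thm}

Here and below, matrices are measured in the operator norm. Letting $R\to\infty$ gives a Liouville theorem.

\begin{cor}
Under \eqref{TV}, an entire solution of $F_a(D^2u)=0$ with $u=o(|x|^2)$ at infinity is affine.
\end{cor}

\begin{rem}
The regularity in Thm.~\ref{main} is optimal. For $n\ge3$, the function $x_1^2-x_2^2+\varphi(x_3)$ solves \eqref{midrange} whenever $\varphi$ is smooth and $|\varphi''|\le2$. Passing to a uniform limit, we find the solution
\[
x_1^2-x_2^2+x_3|x_3|\notin C^2 .
\]
The same construction works for $F_a$ as soon as one weight vanishes. The assumption $a_1,a_n>0$ is also needed: if $a_n=0$, every convex function of one variable is a solution.
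\end{rem}

\begin{rem}
Condition \eqref{TV} holds when the weights first decrease and then increase. Thus it covers $a_1\lambda_1+a_n\lambda_n$ and the sums of truncated Laplacians
\[
(\lambda_1+\dots+\lambda_k)+(\lambda_{n-l+1}+\dots+\lambda_n),\qquad 1\le k,l\le n.
\]
In dimension three it covers every operator \eqref{weighted} that is not uniformly elliptic.
\end{rem}

Some restriction on the weights is unavoidable.

\begin{thm}\label{example}
For every $\alpha\in(0,1]$ there is $K>0$ such that the equation
\[
\lambda_1(D^2u)+K\lambda_3(D^2u)+\lambda_5(D^2u)=0\quad\text{in }B_1\subset\R^5
\]
has a viscosity solution which is not $C^{1,\alpha}$ near the origin.
\end{thm}

Behind Thm.~\ref{main} lies an estimate for a much larger class of equations.

\begin{defn}\label{separated}
Let $\A,\B$ be nonempty compact sets of nonnegative symmetric matrices such that $\tr A+\tr B>0$ for all $A\in\A$, $B\in\B$. Put
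\[
\Phi(X)=\max_{A\in\A}\tr(AX),\qquad \Psi(X)=\min_{B\in\B}\tr(BX),\qquad \tau=\max_{\A}\tr A+\max_{\B}\tr B .
\]
We call $F=\Phi+\Psi$ a \emph{separated Isaacs operator}.
\end{defn}

\begin{thm}\label{general}
Let $F$ be a separated Isaacs operator and let $u\in C(B_R)$ be a viscosity solution of $F(D^2u)=0$.

i) If $u$ is Lipschitz with constant $\ell$, then for all $A\in\A$ and $B\in\B$,
\[
\tr(AD^2u)\le\frac{70\,\tau\ell}{R},\qquad \tr(BD^2u)\ge-\frac{70\,\tau\ell}{R}
\]
in the sense of distributions in $B_{R/2}$.

ii) Suppose that for some constant $\kappa$ and all symmetric $X$,
\begin{equation}\label{coercive}
\|X\|\le\kappa\max\{\Phi(X),-\Psi(X)\}.
\end{equation}
Then $u\in C^{1,1}_{\rm loc}(B_R)$, and \eqref{C11} holds with $C$ depending only on $\kappa\tau$.
\end{thm}

Let us explain the mechanism, pretending that $u,\Phi,\Psi$ are smooth. Put $\phi=\Phi(D^2u)=-\Psi(D^2u)$, and let $A=\Phi'(D^2u)$, $B=\Psi'(D^2u)$. Since $\Phi$ is convex and $\Psi$ is concave,
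\[
B^{kl}\phi_{kl}\ \ge\ A^{ij}B^{kl}u_{ijkl}\ \ge\ -A^{ij}\phi_{ij}.
\]
So $\phi$ is a subsolution of the linearized operator $L=(A+B)^{ij}\partial_{ij}$. This observation is not ours. It originates in the work of Caffarelli and Yuan \cite{CY}, and Collins \cite{Col} used it for equations of twisted type. Those papers prove a priori $C^{2,\alpha}$ estimates for smooth solutions of uniformly elliptic equations, by means of the weak Harnack inequality for $L$. See \cite{CaCa} and \cite{SW} for other nonconvex classes.

In our setting $L$ satisfies no Harnack inequality. We use instead
\[
L|Du|^2\ge 2\tr\bigl(A(D^2u)^2\bigr)\ge\frac{2}{\tau}\,\phi^2,
\]
which requires no lower bound on $A$, and conclude by Bernstein's method. The difficulty is that this computation involves four derivatives of $u$, while viscosity solutions are only known to be continuous and need not be $C^2$. We therefore approximate $u$ by solutions of equations built from bounded averaging operators. These are chosen so that both inequalities survive, uniformly in the approximation parameter. Bernstein's method was developed for nonlocal equations in \cite{CDV}, and our convergence argument follows Barles and Souganidis \cite{BS}.

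\smallskip
Here is the plan of the paper. In \S\ref{notation} we fix notation and recall the comparison principle. The approximation is constructed in \S\ref{approximation}, and the two differential inequalities are established for it in \S\ref{inequalities}. Thm.~\ref{general} and Thm.~\ref{main} are proved in \S\ref{proof1} and \S\ref{proof2}. In \S\ref{other} we prove Thm.~\ref{example} and state what remains open. In the Appendix, we combine Thm.~\ref{main} with the ABP estimate to obtain $C^{1,1-n/p}$ regularity for right-hand sides in $L^p$.

\section{Notation and Standard Facts}\label{notation}

$\bullet$ \textit{Operators.} Until the end of \S\ref{proof2}, $F=\Phi+\Psi$ is as in Defn.~\ref{separated}. Both $F$ and the operators $F_a$ are continuous, nondecreasing and positively homogeneous of degree one. Each satisfies, for some $\tau_0>0$,
\begin{equation}\label{strict}
F(X+tI)\ge F(X)+\tau_0t\qquad(t\ge0).
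\end{equation}
If $u$ solves the equation associated with $(\A,\B)$, then $-u$ solves the one associated with $(\B,\A)$.

\smallskip
$\bullet$ \textit{Solutions.} Solutions, subsolutions and supersolutions of second order equations are continuous and are understood in the viscosity sense of \cite{CIL}. The following facts are standard, and apply to all the operators just mentioned.

\begin{lem}\label{standard}
i) Let $U$ be a bounded open set. If $v,w\in C(\overline U)$ are a subsolution and a supersolution of $F=0$ in $U$, and $v\le w$ on $\partial U$, then $v\le w$ in $U$.

ii) Let $\varphi\in C^2(\overline B_r)$. There is a unique solution $u\in C(\overline B_r)$ of $F=0$ with $u=\varphi$ on $\partial B_r$. It is Lipschitz on $\overline B_r$.
\end{lem}

\begin{proof}
By \eqref{strict}, $v+\epsilon|x|^2$ is a strict subsolution, so i) follows from \cite[\S5.C]{CIL}.

For large $M$, the functions $\varphi\mp M(r^2-|x|^2)$ are a subsolution and a supersolution. Perron's method \cite[Thm.~4.1]{CIL} gives a solution $u$ between them. Hence there is $\ell$ with $|u(x)-u(y)|\le\ell|x-y|$ whenever $y\in\partial B_r$. Applying i) to $u(\cdot+z)$ and $u\pm\ell|z|$ on $B_r\cap(B_r-z)$ gives this bound for all $x,y$.
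\end{proof}

$\bullet$ \textit{Random vectors.} Let $s$ be uniformly distributed on $[0,1]$. Independently, let $\zeta$ be uniformly distributed on the sphere of radius $\sqrt n$ in $\R^n$. For $A\in\A\cup\B$, put
\[
Z_A=\sqrt6\,A^{1/2}\zeta,\qquad Y_A=sZ_A .
\]
The law of $Y_A$ is symmetric, and
\begin{equation}\label{moments}
\E[Y_A\otimes Y_A]=2A,\qquad |Y_A|\le\rho:=\sqrt{6n\tau}.
\end{equation}

\section{Averaging Operators and a Regularized Equation}\label{approximation}

In this section we approximate a given Lipschitz solution by $C^1$ solutions of nonlocal equations.

\begin{defn}
For $0<h<1$ and $A\in\A\cup\B$, let
\[
\LL_Av(x)=\frac1{h^2}\,\E\bigl[v(x+hY_A)-v(x)\bigr].
\]
\end{defn}

These are symmetric convolution operators, so they commute with each other and with derivatives. By \eqref{moments}, if $\chi$ is smooth, then $\LL_A\chi\to\tr(AD^2\chi)$ as $h\to0$, locally uniformly in $x$ and uniformly in $A$.

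Next we smooth the maximum and the minimum. Choose finite $h$-dense subsets $\A_h\subset\A$ and $\B_h\subset\B$. Choose $\epsilon>0$ so that $\epsilon\log N\le h$ for $N=\#\A_h$ and for $N=\#\B_h$. For $t\in\R^N$ let
\[
S(t)=\epsilon\log\Bigl(\frac1N\sum_{i=1}^Ne^{t_i/\epsilon}\Bigr).
\]
The function $S$ is smooth and convex, $S(0)=0$, and $DS(t)$ is a probability vector. Moreover,
\begin{equation}\label{softmax}
\min_i t_i\le S(t)\le\max_i t_i\le S(t)+h .
\end{equation}
Define
\[
\Phi_h[v]=S\bigl((\LL_Av)_{A\in\A_h}\bigr),\qquad
\Psi_h[v]=-S\bigl((-\LL_Bv)_{B\in\B_h}\bigr),\qquad F_h=\Phi_h+\Psi_h .
\]
Then $F_h[\chi]\to F(D^2\chi)$ locally uniformly for smooth $\chi$. Given $v$, let $(p_A(x))_{A\in\A_h}$ and $(q_B(x))_{B\in\B_h}$ be the gradients of $S$ at the two arguments above. The linearization of $F_h$ at $v$ is
\begin{equation}\label{linearization}
Lw(x)=\sum_Ap_A(x)\LL_Aw(x)+\sum_Bq_B(x)\LL_Bw(x).
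\end{equation}
Note that $Lw\le0$ at a global maximum point of $w$.

\smallskip
From now until the end of \S\ref{proof1}, $u$ is a $1$-Lipschitz solution of $F(D^2u)=0$ in $B_1$ with $u(0)=0$. Extend $u$ to a $1$-Lipschitz function on $\R^n$, and truncate it between $-(2-|x|)^+$ and $(2-|x|)^+$. The result, $g$, equals $u$ on $B_1$ and vanishes outside $B_2$. We regard $g$ as a $1$-Lipschitz function on the torus $\T=\R^n/6\mathbb Z^n$.

Fix a smooth $\gamma\ge0$ on $\T$ which is positive exactly on $B_1$ and satisfies $|D\gamma|\le1$. Let $g_h$ be the mollification of $g$ at scale $h$, and put $g_h^\pm=g_h\pm\gamma$. Thus $|Dg_h^\pm|\le2$. With $\beta(t)=\sqrt{1+(t^+)^2}-1$, consider the equation
\begin{equation}\label{regularized}
F_h[v]=hv+h^{-2}\beta(v-g_h^+)-h^{-2}\beta(g_h^--v)\quad\text{on }\T .
\end{equation}
The two penalty terms take the place of a boundary condition.

\begin{lem}\label{existence}
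Equation \eqref{regularized} has a unique solution $v_h\in C(\T)$. It belongs to $C^1(\T)$ and satisfies $|Dv_h|\le2$.
\end{lem}

\begin{proof}
For $v\in C(\T)$ and $z\in\R^n$, let $\G(v,z)$ be the left side minus the right side of \eqref{regularized}, with $g_h^\pm$ replaced by $g_h^\pm(\cdot+z)$. This is a $C^1$ map from $C(\T)\times\R^n$ to $C(\T)$. Since $0\le\beta'\le1$, we have
\[
D_v\G\,w=Lw-cw=2h^{-2}(Pw-w)-cw,\qquad h\le c(x)\le h+2h^{-2},
\]
where $P$ is a positive operator with $P1=1$. For $\theta=(4h^{-2}+h)^{-1}$ it follows that
\[
\|I+\theta D_v\G\|\le1-\theta h .
\]
Hence $v\mapsto v+\theta\G(v,z)$ is a contraction, and $\G(\cdot,z)$ has a unique zero. If $v_h$ is the zero for $z=0$, then the zero for general $z$ is $v_h(\cdot+z)$. The same bound shows that $D_v\G$ is invertible. By the implicit function theorem, $z\mapsto v_h(\cdot+z)$ is a $C^1$ map into $C(\T)$. That is, $v_h\in C^1(\T)$.

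Let $e$ be a unit vector and $w=\partial_ev_h$. Differentiating \eqref{regularized} gives
\[
Lw=hw+c^+(w-\partial_eg_h^+)+c^-(w-\partial_eg_h^-),\qquad c^\pm\ge0 .
\]
If $\max w>2$, the right side is positive at a maximum point of $w$, while the left side is not. So $w\le2$.
\end{proof}

\begin{lem}\label{convergence}
As $h\to0$, $v_h\to u$ uniformly on $B_1$. For all small $h$,
\begin{equation}\label{interior}
\Phi_h[v_h]+\Psi_h[v_h]=hv_h\quad\text{in }B_{9/10}.
\end{equation}
\end{lem}

\begin{proof}
Suppose that $m=\max(v_h-g_h^+)>0$. At a maximum point we have $\LL_Av_h\le\LL_Ag_h^+\le2\rho/h$ for all $A\in\A\cup\B$. At that point also $v_h\ge-2$, and the last term of \eqref{regularized} vanishes. Therefore $\beta(m)\le4\rho h+2h^3$. Arguing likewise with $g_h^--v_h$, we get
\[
|v_h-g|\le\gamma+o(1)\quad\text{uniformly on }\T .
\]
By Lem.~\ref{existence}, the family $(v_h)$ is precompact as $h\to0$. Let $v$ be a uniform limit along a sequence $h\to0$. Then $v=u$ on $\partial B_1$.

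We claim that $v$ is a subsolution of $F=0$ in $U=\{x\in B_1:v>u\}$. On compact subsets of $U$ we have $v_h>g_h^-$ for small $h$, so $F_h[v_h]\ge hv_h$ there. Let $\chi$ be smooth, and let $v-\chi$ have a strict maximum over a closed ball in $U$ at its center $x_0$. The maximum points $x_h$ of $v_h-\chi$ over this ball tend to $x_0$. Since $|hY_A|\le\rho h$, for small $h$ we have $\LL_Av_h(x_h)\le\LL_A\chi(x_h)$ for all $A\in\A\cup\B$. Thus $F_h[\chi](x_h)\ge hv_h(x_h)$, and in the limit $F(D^2\chi(x_0))\ge0$. This proves the claim.

Since $v=u$ on $\partial U$, Lem.~\ref{standard} shows that $U$ is empty. In the same way $\{x\in B_1: v<u\}$ is empty. Hence $v_h\to u$ on $B_1$. Finally, $\gamma$ has a positive minimum on $\overline B_{9/10}$, so both penalty terms vanish there for small $h$.
\end{proof}

\section{Two Differential Inequalities}\label{inequalities}

In this section we prove the nonlocal versions of the two inequalities from the Introduction. The radial factor $s$ was included in $Y_A$ for the sake of the next lemma.

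\begin{lem}\label{hardy}
For $v\in C^1$, put $\Gamma_A(x)=h^{-2}\,\E|Dv(x+hY_A)-Dv(x)|^2$. Then
\[
(\LL_Av)^2\le2\,(\tr A)\,\Gamma_A .
\]
\end{lem}

\begin{proof}
For a fixed vector $Z$, Fubini's theorem gives
\[
\int_0^1\bigl(v(x+hsZ)-v(x)\bigr)\,ds=h\int_0^1(1-s)\,Z\cdot Dv(x+hsZ)\,ds .
\]
Take $Z=Z_A$ and use $\E Z_A=0$. We obtain
\[
\LL_Av(x)=h^{-1}\,\E\bigl[(1-s)Z_A\cdot\bigl(Dv(x+hY_A)-Dv(x)\bigr)\bigr].
\]
Since $\E[(1-s)^2|Z_A|^2]=2\tr A$, the lemma follows from the Cauchy--Schwarz inequality.
\end{proof}

Now let $h$ be so small that \eqref{interior} holds and $\rho h<1/40$. Write
\[
v=v_h,\qquad \phi=\Phi_h[v],\qquad\psi=\Psi_h[v],
\]
and let $L$ be the linearization \eqref{linearization} at $v$.

\begin{prop}\label{key}
At every $x_0\in B_{7/8}$ with $\phi(x_0)>0$,
\[
L\phi(x_0)\ge0\qquad\text{and}\qquad L|Dv|^2(x_0)\ge\frac{\phi(x_0)^2}{2\tau}.
\]
\end{prop}

\begin{proof}
Freeze the weights at $x_0$, and put
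\[
\LL^p=\sum_Ap_A(x_0)\LL_A,\qquad\LL^q=\sum_Bq_B(x_0)\LL_B .
\]
These operators have constant coefficients, so they commute. By the convexity of $S$ and $S(0)=0$,
\begin{equation}\label{euler}
\LL^pv(x_0)\ge\phi(x_0)>0 .
\end{equation}
Convexity also gives, for every $y$,
\begin{align*}
\phi(y)-\phi(x_0)&\ge\LL^pv(y)-\LL^pv(x_0),\\
\psi(y)-\psi(x_0)&\le\LL^qv(y)-\LL^qv(x_0).
\end{align*}
Average the first line with the kernel of $\LL^q$, and the second with the kernel of $\LL^p$. At $x_0$ this yields
\[
\LL^q\phi\ \ge\ \LL^q\LL^pv\ =\ \LL^p\LL^qv\ \ge\ \LL^p\psi .
\]
By \eqref{interior}, $\psi=hv-\phi$ on $\overline B_{\rho h}(x_0)$. Hence, at $x_0$,
\[
L\phi=\LL^p\phi+\LL^q\phi\ge h\,\LL^pv\ge0 .
\]

For the second inequality, differentiate \eqref{interior} to get $L(Dv)=h\,Dv$. We also have the identity $\LL_A|Dv|^2=2Dv\cdot\LL_ADv+\Gamma_A$. Therefore, at $x_0$,
\[
L|Dv|^2=2h|Dv|^2+\sum_Ap_A\Gamma_A+\sum_Bq_B\Gamma_B
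\ge\frac1{2\tau}\sum_Ap_A(\LL_Av)^2\ge\frac{(\LL^pv)^2}{2\tau},
\]
by Lem.~\ref{hardy} and Jensen's inequality. Now use \eqref{euler}.
\end{proof}

\section{Proof of the Hessian Estimates I}\label{proof1}

In this section we localize Prop.~\ref{key} and pass to the limit. We keep the notation of \S\ref{inequalities}.

\begin{lem}\label{bernstein}
For all small $h$, we have $\phi\le69\,\tau$ in $B_{1/2}$.
\end{lem}

\begin{proof}
Let $d(x)=(\frac34-|x|^2)^+$, regarded as a function on $\T$. It is supported in $B_{7/8}$. Let $x_0$ be a maximum point on $\T$ of
\[
Q=d^4(\phi^+)^2+72\,\tau^2|Dv|^2 .
\]
We claim that, for small $h$, either $\phi(x_0)\le0$ or $d(x_0)<h^{2/3}$.

Suppose not. Then $d=(1+O(h^{1/3}))\,d(x_0)$ on $\overline B_{\rho h}(x_0)$. In particular $\omega=d^{-4}$ is smooth on this ball, and there
\[
D^2\omega=8d^{-5}I+80d^{-6}\,x\otimes x\le60\,d^{-6}I .
\]
Taylor's formula and \eqref{moments} give $L\omega(x_0)\le60\,\tau\,(1+O(h^{1/3}))\,d(x_0)^{-6}$. As $d\le\frac34$, for small $h$ we obtain
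\begin{equation}\label{cutoff}
\omega^{-2}L\omega\le35\,\tau\quad\text{at }x_0 .
\end{equation}
Put $t=\phi(x_0)/\omega(x_0)>0$. On $\overline B_{\rho h}(x_0)$,
\[
d^4(\phi^+)^2=\frac{(\phi^+)^2}{\omega}\ge2t\phi^+-t^2\omega\ge2t\phi-t^2\omega,
\]
with equality at $x_0$. By Prop.~\ref{key} and \eqref{cutoff}, at $x_0$ we have
\[
LQ\ge2t\,L\phi-t^2L\omega+72\,\tau^2L|Dv|^2\ge-35\,\tau\phi^2+36\,\tau\phi^2>0 .
\]
This is impossible at a maximum point, and the claim follows.

Since $|Dv|\le2$, \eqref{softmax} gives $|\phi|\le2\rho/h$. So in both cases of the claim,
\[
\max_\T Q\le4\rho^2h^{2/3}+288\,\tau^2\le(17\tau)^2
\]
for small $h$. On $B_{1/2}$ we have $d\ge\frac12$, and hence $\phi\le68\,\tau$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{general} i)]
By scaling and subtracting a constant, we may assume $R=\ell=1$ and $u(0)=0$. Given $A\in\A$, choose $A_h\in\A_h$ with $A_h\to A$. By \eqref{softmax} and Lem.~\ref{bernstein}, for small $h$,
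\[
\LL_{A_h}v_h\le\Phi_h[v_h]+h\le70\,\tau\quad\text{in }B_{1/2}.
\]
Let $0\le\chi\in C_c^\infty(B_{1/2})$. By the symmetry of $\LL_{A_h}$ and Lem.~\ref{convergence},
\[
\int u\,\tr(AD^2\chi)=\lim_{h\to0}\int v_h\,\LL_{A_h}\chi=\lim_{h\to0}\int\chi\,\LL_{A_h}v_h\le70\,\tau\int\chi .
\]
This is the first inequality. The second follows by applying the first to $-u$.
\end{proof}

\section{Proof of the Hessian Estimates II}\label{proof2}

In this section we remove the Lipschitz assumption, and then specialize to $F_a$.

\begin{proof}[Proof of Thm.~\ref{general} ii)]
Put $C_1=70\kappa\tau$. Taking $X=I$ in \eqref{coercive} shows that $C_1\ge1$.

Let $w$ be an $\ell$-Lipschitz solution in a ball $B_r(x)$. The inequalities of part i) hold pointwise for the mollifications of $w$, on slightly smaller balls. Then \eqref{coercive} bounds their Hessians. It follows that $w\in C^{1,1}(B_{r/2}(x))$, and
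\begin{equation}\label{fromLip}
\|D^2w\|_{L^\infty(B_{r/2}(x))}\le C_1\ell/r .
\end{equation}

Next let $w$ be a Lipschitz solution in $B=B_{3R/4}$. Put $\delta(x)=\operatorname{dist}(x,\partial B)$ and $N=\sup_B\delta|Dw|$, which is finite. Fix $x\in B$ and write $\delta=\delta(x)$. On $B_{\delta/2}(x)$ we have $|Dw|\le2N/\delta$, so by \eqref{fromLip},
\begin{equation}\label{local}
\|D^2w\|_{L^\infty(B_{\delta/4}(x))}\le4C_1N/\delta^2 .
\end{equation}
Taylor's formula along the segment from $x$ of length $\delta/(4C_1)$ in the direction of $Dw(x)$ now gives
\[
\delta\,|Dw(x)|\le4C_1\osc_Bw+\tfrac12N .
\]
Hence $N\le8C_1\osc_Bw$. Since $\delta\ge R/4$ on $B_{R/2}$, this and \eqref{local} bound the left side of \eqref{C11} for $w$ by $C\osc_Bw$, with $C$ depending only on $C_1$.

Finally let $u$ be a continuous solution in $B_R$. Choose smooth functions $\varphi_k$ converging to $u$ uniformly on $\partial B$. By Lem.~\ref{standard}, the solutions $w_k$ in $B$ with boundary values $\varphi_k$ are Lipschitz and converge uniformly to $u$. The estimate passes to the limit and gives \eqref{C11}. Applying it on small balls around each point gives $u\in C^{1,1}_{\rm loc}(B_R)$.
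\end{proof}

\begin{lem}\label{splitting}
Suppose that the weights in \eqref{weighted} satisfy \eqref{TV} and are not all equal. Then $F_a$ is a separated Isaacs operator satisfying \eqref{coercive}.
\end{lem}

\begin{proof}
Let $V$ be the left side of \eqref{TV}, and let $m=(a_1+a_n-V)/4\ge0$. Define
\[
b_i=m+\sum_{j<i}(a_{j+1}-a_j)^+,\qquad c_i=a_i-b_i=a_1-m-\sum_{j<i}(a_j-a_{j+1})^+ .
\]
Then $b$ is nondecreasing and $c$ is nonincreasing. Since $\sum_{j<n}(a_j-a_{j+1})^+=(V+a_1-a_n)/2$, we have $c_n=m=b_1$. So $b$ and $c$ are nonnegative. Also $b_n\ge c_n$ and $c_1\ge b_1$, whence $b_n\ge a_n/2>0$ and $c_1\ge a_1/2>0$.

Let $\A$ and $\B$ consist of the symmetric matrices with spectra $b$ and $c$, respectively. By Ky Fan's trace inequality,
\[
\Phi(X)=\sum_ib_i\lambda_i(X),\qquad\Psi(X)=\sum_ic_i\lambda_i(X).
\]
Thus $F_a=\Phi+\Psi$.

By homogeneity and compactness, \eqref{coercive} will follow once we show that $\Phi(X)\le0\le\Psi(X)$ forces $X=0$. We have
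\begin{align*}
n\Phi(X)-\Bigl(\sum_i b_i\Bigr)\tr X&=\sum_{i<j}(b_j-b_i)(\lambda_j-\lambda_i)\ge0,\\
n\Psi(X)-\Bigl(\sum_i c_i\Bigr)\tr X&=\sum_{i<j}(c_j-c_i)(\lambda_j-\lambda_i)\le0 .
\end{align*}
If $\Phi(X)\le0\le\Psi(X)$, these give $\tr X=0$, and every term in both sums vanishes. As $a$ is not constant, $b_n\ne b_1$ or $c_n\ne c_1$. Therefore $\lambda_n=\lambda_1$, and $X=0$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{main}]
If the weights are all equal, $u$ is harmonic. Otherwise apply Lem.~\ref{splitting} and Thm.~\ref{general} ii). For \eqref{midrange}, take both $\A$ and $\B$ to be $\{e\otimes e:|e|=1\}$. Then $\Phi=\lambda_n$ and $\Psi=\lambda_1$, so $\tau=2$ and $\kappa=1$ in every dimension.
\end{proof}

\section{General Weights}\label{other}

In this section we show that \eqref{TV} cannot simply be dropped. We use Cartan's cubic in $\R^5$, which was brought into the study of singular solutions by Nadirashvili, Tkachev and Vl\u{a}du\c{t} (\cite{NTV}, \cite{NV}). Here it serves as a barrier.

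Identify $\R^5$ with the traceless symmetric $3\times3$ matrices, with $|x|^2=\tr x^2$. The group $SO(3)$ acts isometrically by conjugation and fixes no nonzero vector. Let $P(x)=3\sqrt6\,\det x$. The diagonal matrices form a plane with polar coordinates
\[
x=r\sqrt{2/3}\;\operatorname{diag}\bigl(\cos\theta,\ \cos(\theta-\tfrac{2\pi}3),\ \cos(\theta+\tfrac{2\pi}3)\bigr),
\]
in which $P=r^3\cos3\theta$. Every $x$ with $P(x)>0$ is conjugate to such a matrix with $0\le\theta<\pi/6$. If $P(x)=0$, then $x$ is conjugate to $-x$.

\begin{lem}\label{barrier}
There is an absolute constant $C_2$ with the following property. If $0<\sigma\le1$ and $K\ge C_2/\sigma$, then $w=|x|^{\sigma-2}P$ satisfies
\[
(\lambda_1+K\lambda_3+\lambda_5)(D^2w)\ge0\quad\text{in }\{P>0\}.
\]
\end{lem}

\begin{proof}
By invariance, homogeneity and continuity, it suffices to consider a diagonal $x$ with $r=1$ and $0<\theta<\pi/6$. Its entries $x_i$ are distinct, and $Dw(x)$ is diagonal, with entries $w_i$ say.

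Differentiating the equivariance of $Dw$ gives $D^2w(x)[\Omega,x]=[\Omega,Dw(x)]$ for skew-symmetric $\Omega$. So the three elementary off-diagonal symmetric matrices are eigenvectors of $D^2w(x)$, with eigenvalues $(w_i-w_j)/(x_i-x_j)$. In the diagonal plane $w=r^{1+\sigma}\cos3\theta$, and the lines $\{x_i=x_j\}$ have polar angles $\theta_0\in\{0,\pm\pi/3\}$. The three eigenvalues are therefore
\[
\mu(\theta_0)=(1+\sigma)\cos3\theta-3\sin3\theta\,\cot(\theta-\theta_0).
\]
Clearly $\mu(\pi/3)\ge\sigma\cos3\theta$. Put $t=\pi/6-\theta$. Since $3\tan t\le\tan3t$,
\[
\mu(-\pi/3)=(1+\sigma)\sin3t-3\cos3t\,\tan t\ge\sigma\sin3t=\sigma\cos3\theta .
\]
In the radial direction, $w_{rr}=\sigma(1+\sigma)\cos3\theta$. Thus $D^2w\ge\sigma\cos3\theta$ as a quadratic form on a three-dimensional subspace, and
\[
\lambda_3(D^2w)\ge\sigma\cos3\theta .
\]

The function $(\lambda_1+\lambda_5)(D^2w)$ is Lipschitz on the unit sphere, uniformly in $\sigma$. It is odd and invariant under conjugation, so it vanishes on $\{P=0\}$, and in particular at $\theta=\pi/6$. Hence it is bounded in absolute value by $C_2\cos3\theta$. The lemma follows.
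\end{proof}

\begin{proof}[Proof of Thm.~\ref{example}]
Take $\sigma=\alpha/2$ and $K=C_2/\sigma$. Let $u$ be the solution in $B_1$ with boundary values $P$, given by Lem.~\ref{standard}. The operator is odd and orthogonally invariant. By uniqueness, $u$ is odd and invariant under conjugation, so it vanishes on $\{P=0\}$.

Therefore $u=w$ on the boundary of $\{P>0\}\cap B_1$. By Lem.~\ref{barrier} and comparison, $u\ge w$ in this set. For a unit vector $e$ with $P(e)=1$ we obtain
\[
u(0)=0,\qquad u(re)\ge r^{1+\alpha/2}\quad(0<r<1).
\]
If $u$ were $C^{1,\alpha}$ near $0$, then $Du(0)$ would be fixed by $SO(3)$, hence zero. This would give $u(re)=O(r^{1+\alpha})$, a contradiction.
\end{proof}

Our results do not decide the following two questions.

\smallskip
\textbf{Question 1.} Suppose that $n\ge4$, that some weight vanishes, and that \eqref{TV} fails. Are solutions of $F_a(D^2u)=0$ of class $C^1$? By Thm.~\ref{example}, any H\"older exponent for the gradient must in general depend on the weights.

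\smallskip
\textbf{Question 2.} Suppose that all weights are positive and \eqref{TV} holds. Are solutions of class $C^{2,\alpha}$?

\section{Appendix: Right-Hand Sides in $L^p$}

In this appendix we extend Caffarelli's perturbation argument \cite[Ch.~8]{CC} to the operators of Thm.~\ref{main}.

\begin{thm}\label{Lp}
Let $F_a$ satisfy \eqref{weighted} and \eqref{TV}. Let $n<p<\infty$ and $\alpha=1-n/p$. If $f\in C(B_1)\cap L^p(B_1)$ and $u$ is a bounded solution of $F_a(D^2u)=f$ in $B_1$, then
\[
\|u\|_{C^{1,\alpha}(\overline B_{1/2})}\le C\bigl(\|u\|_{L^\infty(B_1)}+\|f\|_{L^p(B_1)}\bigr),
\]
where $C$ depends only on $a$ and $p$.
\end{thm}

Let $\M^\pm$ be the Pucci operators with ellipticity constants $\min(a_1,a_n)/n$ and $\sum a_i$. Separating the positive and negative eigenvalues, one finds (compare \cite{FV})
\begin{equation}\label{pucci}
\M^-(X)\le F_a(X)\le\M^+(X).
\end{equation}
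There is no such bound for $F_a(X)-F_a(Y)$ in general. The next lemma avoids the need for one by working on the contact set.

\begin{lem}\label{compactness}
Let $F_a(D^2u_k)=f_k$ in $B_1$, with $f_k$ continuous, $|u_k|\le1$ and $\|f_k\|_{L^n(B_1)}\to0$. Then a subsequence of $(u_k)$ converges locally uniformly to a solution of $F_a(D^2u)=0$.
\end{lem}

\begin{proof}
By \eqref{pucci} and the Krylov--Safonov estimate \cite[Prop.~4.10]{CC}, a subsequence converges locally uniformly to some $u$. Suppose that $u$ is not a supersolution. Then there are a quadratic polynomial $\varphi$, a ball $B=B_r(x_0)\Subset B_1$ and $\epsilon>0$ such that
\[
F_a(D^2\varphi)\ge\epsilon,\qquad u(x_0)=\varphi(x_0),\qquad u-\varphi\ge2\epsilon\quad\text{on }\partial B .
\]
For large $k$, the function $w_k=u_k-\varphi-\epsilon$ is nonnegative on $\partial B$, and $w_k(x_0)\le-\epsilon/2$. By \eqref{pucci}, $\M^-(D^2w_k)\le|f_k|+C$, with $C$ independent of $k$.

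Let $E_k$ be the set of points of $B$ at which an affine function touches $w_k$ from below in $B$. The ABP estimate \cite[Thm.~3.2]{CC} gives
\[
\epsilon/2\le C\Bigl(\int_{E_k}(|f_k|+C)^n\Bigr)^{1/n}.
\]
On $E_k$, the definition of a supersolution gives $f_k\ge F_a(D^2\varphi)\ge\epsilon$. So the right side is at most $C(1+C/\epsilon)\|f_k\|_{L^n}$, which tends to zero. This contradiction shows that $u$ is a supersolution. The subsolution property is proved in the same way.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{Lp}]
By Thm.~\ref{main}, there is $C_3$ such that every solution $v$ of the homogeneous equation in $B_1$ with $|v|\le1$ satisfies $|v-l|\le C_3|x|^2$ in $B_{1/2}$, for an affine function $l$ with $|l(0)|+|Dl|\le C_3$. Fix $\sigma\in(0,\frac12)$ with $C_3\sigma^2\le\frac12\sigma^{1+\alpha}$.

By Lem.~\ref{compactness}, there is $\delta>0$ with the following property. If $F_a(D^2u)=f$ and $|u|\le1$ in $B_1$, and $\|f\|_{L^p(B_1)}\le\delta$, then
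\[
|u-l|\le\sigma^{1+\alpha}\quad\text{in }B_\sigma
\]
for an affine $l$ with $|l(0)|+|Dl|\le C_3$.

The function $\sigma^{-1-\alpha}(u-l)(\sigma x)$ solves the equation with right-hand side $\sigma^{1-\alpha}f(\sigma x)$. Since $1-\alpha=n/p$, this right-hand side again has $L^p(B_1)$ norm at most $\delta$. Iterating, we obtain affine functions $l_k$ with
\[
|u-l_k|\le\sigma^{k(1+\alpha)}\ \text{ in }B_{\sigma^k},\qquad
|(l_{k+1}-l_k)(0)|+\sigma^k|D(l_{k+1}-l_k)|\le C_3\sigma^{k(1+\alpha)}.
\]
They converge to an affine function $l_\infty$ with $|u-l_\infty|\le C|x|^{1+\alpha}$. After normalizing $u$, we apply this in $B_{1/2}(x)$ for every $x\in\overline B_{1/2}$. These pointwise expansions give the stated estimate.
\end{proof}

\end{document}
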